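\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\cG}{\mathcal G}
\newcommand{\one}{\mathbf 1}
\newcommand{\dG}{d\Gamma}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\diam}{\operatorname{diam}}

\title{\bf Asymptotic completeness in the presence of\\ a Gauss law constraint.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
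We study gauge theories with dynamical fermions in two spacetime dimensions, defined by their light-front Hamiltonians without cutoffs. For every compact connected gauge group, all positive fermion masses and all nonzero couplings, we prove asymptotic completeness at all energies. Each state which obeys the Gauss law is both an incoming and an outgoing scattering state of stable colourless particles. Hence the superselection charges which survive the constraint are exactly those which can be composed from the charges of these particles. Two-dimensional QCD with finitely many colours is an example.
\end{abstract}

\section{Introduction}

A gauge field coupled to fermions obeys a Gauss law, and usually has global charges as well. Baumg\"artel and Grundling \cite{BG} asked what is left of the superselection structure of such a system once the constraint is imposed. They found algebraic conditions for its survival, but their example had no dynamics. With dynamics the question takes a sharper form, which is the problem of confinement. Does every physical state break up into stable colourless particles, which account for all the surviving charges?

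We prove that it does in two dimensions. The model is the light-front Hamiltonian of 't~Hooft's theory \cite{tH} at a finite number of colours, with all pair creation terms kept \cite{HBP,KS}. We do not compute the scattering operator or show that it differs from the identity. Nor do we compare the model with Euclidean constructions such as the one sketched in \cite{KK}.

Asymptotic completeness is known for nonrelativistic many-body systems \cite{SS,Gr,Ya,De} and for field theories with a space cutoff \cite{DG}. For massive interacting relativistic fields, the published results at all energies which we know of concern models built from a prescribed factorising scattering matrix \cite{Le,Ta}. For weakly coupled $P(\varphi)_2$ there are results in the two- and three-particle regions \cite{SZ,CD}, and a general criterion is given in \cite{DyG}.

The convex propagation observables below are modelled on those of Graf \cite{Gr} and Yafaev \cite{Ya}. The use of asymptotic velocities comes from \cite{De}, and the cutting of Fock space from \cite{DG}. We make no estimate of the forces between clusters. Instead, the electric energy makes distant clusters colourless, causality makes them evolve independently, and Lorentz covariance makes their centres of mass move uniformly.

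Section 2 defines the model and Section 3 sets up the kinematics of clusters. Section 4 contains the results and Section 5 an example. The longer proofs are collected in Section 6.

\section{Fundamentals of the model}

\subsection{Fields, constraint and dynamics}

Let $V$ be a finite-dimensional real Euclidean space and $G\subset SO(V)$ a closed connected subgroup. Dirac fermions are included by regarding a complex representation as a real one. Let $m$ be a positive definite matrix commuting with $G$, with least eigenvalue $m_0$. Let $(X_a)$ be a basis of the Lie algebra of $G$, orthonormal for some invariant scalar product. This scalar product fixes the couplings.

Let $\cH$ be the antisymmetric Fock space over $L^2(\R_+;V_\C)$, with vacuum $\Omega$, annihilators $b(p)$, number operator $N$ and momentum $P=\dG(p)$. We call its quanta {\bf partons}. The field on the light ray is
\[
\psi(x)=(2\pi)^{-1/2}\int_0^\infty\big(e^{ipx}b^*(p)+e^{-ipx}b(p)\big)\,dp ,
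\]
and $\cF(I)$ is the von Neumann algebra which it generates in an interval $I$. We embed $\cH$ in the Fock space $\wh\cH$ over $L^2(\R;V_\C)$, where partons have positions $x_i=-i\partial/\partial p_i$. The {\bf probability} of an event is the squared norm of the corresponding projection of a vector. We put $\diam=\max|x_i-x_j|$.

The current has the Fourier components
\[
J_X(k)=i\int_0^\infty b^*(p)\cdot Xb(p+k)\,dp+\frac i2\int_0^kb(p)\cdot Xb(k-p)\,dp ,\qquad k>0 .
\]
In light-cone gauge the Gauss law makes the electric field a primitive of the current, and the Hamiltonian is the form
\begin{equation}\label{q}
q(\xi)=\langle\xi,\dG(m^2/p)\xi\rangle+\frac1\pi\sum_a\int_0^\infty\|J_{X_a}(k)\xi\|^2\,\frac{dk}{k^2}\ \in[0,\infty].
\end{equation}
Each $n$-parton component of $J_X(k)\xi$ is locally square integrable in $k$ and depends continuously on $\xi$. So $q$ is defined on all of $\cH$ and is closed.

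Put $S_a(k)=\dG(iX_ae^{ikx})$ on $\wh\cH$. By Plancherel's theorem, $\pi^{-1}\sum_a\int_0^\infty\|S_a(k)\xi\|^2dk/k^2$ is the form of the {\bf electric energy}
\[
\cE=\int_\R\big(\text{Casimir operator of the partons left of $x$}\big)\,dx .
\]
The vector $(S_a(k)-J_{X_a}(k))\xi$ consists of a term with one negative momentum, and of the pair annihilation term. The first has squared norm at most $C\langle\xi,\dG(\one_{p<k})\xi\rangle$. The second has squared norm at most $Ck\int_0^k\|b(p)b(k-p)\xi\|^2dp$. Hence
\begin{equation}\label{compare}
\sum_a\int_0^\infty\|(S_a(k)-J_{X_a}(k))\xi\|^2\,\frac{dk}{k^2}\le C\langle\xi,N\dG(1/p)\xi\rangle .
\end{equation}
If we keep only $N\le n$ on the left, only $N\le n+2$ enters on the right.

It follows that $q$ is finite only on the space $\cH_G$ of $G$-invariant vectors, the {\bf singlets}. It is finite on the dense set of finite-parton singlets with wave functions in $C_c^\infty((0,\infty)^n)$. Thus $q$ defines a positive selfadjoint operator $K$ on $\cH_G$. What remains of the Gauss law is the constraint $\xi\in\cH_G$. If $e$ projects onto $\cH_G$, the T-procedure used in \cite{BG}, applied to the constraint $1-e$ in $C^*(\cF(I),e)$, gives $e\cF(I)e\cong\cF(I)^G$.

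Put $U(t)=e^{-itK}$, $H=P+K$ and $D=\dG(\sqrt p\,x\sqrt p)$. The form $q$ is translation invariant and homogeneous under dilations. So $K$ commutes with $P$, and
\begin{equation}\label{boost}
U(t)^*DU(t)=D+tK .
\end{equation}
Thus $P,K,D$ generate a positive energy representation of the Poincar\'e group. On $\cH_G\ominus\C\Omega$ the mass $M=(PK)^{1/2}$ is at least $m_0$. Separating $P$ from the fractions $p_i/P$, we write this space as $L^2(\R_+)\otimes\cK$, and $M$ acts on $\cK$. Complex conjugation of wave functions commutes with $P$ and $K$, and reverses both positions and time. We call it {\bf reflection}.

\subsection{Causality}

\begin{pro}\label{causal}
For $s\ge0$ and $z\in\R$ we have $U(s)^*\cF(-\infty,z)^GU(s)\subset\cF(-\infty,z)^G$ on $\cH_G$.
\end{pro}

So signals travel only to the right, and the spacetime translates of the algebras $\cF(I)^G$ form a graded-local net. For free fields this is a result of Longo and Witten \cite{LW}. Its use for constructing massive models from the light ray is discussed in \cite{BT}.

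\section{Kinematics for clusters}

We consider bounded families of vectors and operators which depend on a length $R\to\infty$. Write $A\approx B$ if $\|A-B\|=O(R^{-\gamma})$ for some $\gamma>0$, and $A\lesssim B$ if $A\le B+O(R^{-\gamma})$. Such errors are summable along geometric sequences of $R$.

Times and other parameters may also depend on $R$. A relation proved for all families holds uniformly, as one sees by choosing a worst case for each $R$. Vectors may carry a spectator tensor factor, which affects none of the proofs.

\begin{lem}\label{calc}
Let $A_1,\dots,A_n$ be selfadjoint families with $[A_i,A_j]\approx0$. There is a functional calculus $f\mapsto f(A)$ for H\"older continuous $f$ which is linear, multiplicative and positive up to $\approx$. A family which intertwines two such tuples up to $\approx$ does the same for their functions.
\end{lem}

\begin{proof}
Cut $f$ off far away, mollify it on the scale $R^{-\epsilon}$, and put $f(A)=\int\wh f(\theta)e^{i\theta\cdot A}d\theta$. For functions whose derivatives of order $j$ are $O(R^{C_j\epsilon})$, the product rule holds with error $O(R^{C\epsilon-\gamma})$, and so does intertwining. If $f\ge0$, then $f+R^{-\epsilon}$ is the square of such a function. For small $\epsilon$ this gives positivity, and hence $\|f(A)\|\lesssim\sup|f|$. The last bound controls the errors of mollification.
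\end{proof}

From now on, commutation of families is meant up to $\approx$. Sometimes it will hold only at bounded energy, or in a bounded region. We then apply the lemma after multiplying by smooth cutoffs, which will be shown to commute with the operators concerned.

\begin{defi}
A family $\xi$ in $\cH_G$ {\bf has energy $\le E$} if $g(H)\xi\approx\xi$ for each $g\in C_c^\infty(\R)$ equal to $1$ near $[0,E]$. It is {\bf moderate} if, for some $E$, we have $\one(P\le E,\,K\le R^\delta)\xi\approx\xi$ for every $\delta>0$. It {\bf avoids} $I\subset\R$ if the probability of a parton in $I$ is $\approx0$. It {\bf lies in} $I$ if it avoids the complement of $I$.
\end{defi}

Where $P$ or $K$ is bounded on a family in this sense, we tacitly cut it off smoothly.

Let {\bf cuts} $z_1<\dots<z_{r-1}$ divide $\R$ into intervals $I_1,\dots,I_r$. Second quantisation of $\phi\mapsto\bigoplus_i\one_{I_i}(x)\phi$ gives an isometry $\wh W:\wh\cH\to\wh\cH^{\otimes r}$. Let $W:\cH_G\to\cH_G^{\otimes r}$ be its compression. Then $W^*$ restricts each factor to its interval and takes the exterior product. The space $\cH_G^{\otimes r}$ carries the model for $(G^r,V^r)$, so all our statements apply to it. We mark its operators by a tilde.

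Put $\rho=R^{1/4}$. A family {\bf has gaps} if it avoids the $2\rho$-neighbourhoods of the cuts. A moderate family in $\cH_G^{\otimes r}$ is {\bf separated} if it has gaps and its $i$-th factor lies in $I_i$. The confining force enters through the next lemma.

\begin{lem}\label{cut}
Up to $\approx$, the maps $W$ and $W^*$ are mutually inverse bijections between the moderate families with gaps and the separated families. On these they agree with $\wh W$ and $\wh W^*$.
\end{lem}

A {\bf test function} is a real Lipschitz function on $\R$ which is constant near $+\infty$ and near $-\infty$. We measure the distribution of momentum in space by
\[
\mu(F)=g(P)\,\dG\big(\sqrt p\,F(x/R)\sqrt p\big)\,g(P)\,\one(N\le R^{1/100}).
\]
Here $g\in C_c^\infty$ equals $1$ on a range of momenta larger than all those under consideration. These operators are uniformly bounded and commute with $G$. They are positive for $F\ge0$, and $\mu(1)\approx P$ on moderate families.

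\begin{lem}\label{mu}
\begin{itemize}
\item[(i)] The $\mu(F)$ commute with each other and with smooth functions of $P$. On moderate families with gaps, $W\mu(F)\approx\wt\mu(F)W$.
\item[(ii)] In any family $\mu(F)\xi$, the probability of having no parton in $R\operatorname{supp}F$ is $\approx0$.
\item[(iii)] Let $F\ge0$, let $\xi$ be moderate, and let $\langle\xi,\mu(F)\xi\rangle\approx0$. Then $\xi$ avoids $R\{F\ge c\}$ for each $c>0$.
\end{itemize}
\end{lem}

\section{Scattering with constraints}

The space of {\bf stable particles} $\cH_1$ is the closed span of the eigenvectors of $M$ in $\cH_G\ominus\C\Omega$. Their mass shells need not be isolated. Let $\cH_{\rm as}$ be the Fock space over $\cH_1$, with Bose statistics for even $N$ and Fermi statistics for odd $N$. The {\bf velocity} $K/P$ has continuous spectrum on $\cH_1$. So the $r$-particle part of $\cH_{\rm as}$ is canonically the subspace of $\cH_1^{\otimes r}$ on which the velocities increase.

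\begin{teo}\label{main}
\begin{itemize}
\item[(i)] Let $\phi_i\in\cH_1$ have velocities in $(c_{i-1},c_i)$, where $c_0<\dots<c_r$. Let $W_t$ belong to the cuts $c_1t,\dots,c_{r-1}t$. Then
\[
\Omega_+(\phi_1\cdots\phi_r)=\lim_{t\to\infty}U(-t)\,W_t^*\big(U(t)\phi_1\otimes\dots\otimes U(t)\phi_r\big)
\]
exists and is independent of the $c_i$. It defines a unitary operator from $\cH_{\rm as}$ \emph{onto} $\cH_G$. The same holds for $\Omega_-$, defined by $t\to-\infty$ with the factors in the opposite order. Both intertwine the Poincar\'e group, and every element of $O(V)$ which commutes with $G$ and $m$.
\item[(ii)] The eigenvalues of $M$ on $\cK$, counted with multiplicity, can accumulate only at sums of two or more eigenvalues. In particular the least mass is an isolated eigenvalue of finite multiplicity.
\end{itemize}
\end{teo}

As in Haag--Ruelle theory, the product $W^*$ is realised by commuting localised operators which create the factors from the vacuum; see the proof of Lemma~\ref{local}.

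The next three subsections give the steps towards Theorem~\ref{main}. In them, positions are measured in units of $R$. Lying in a closed interval then means lying in each fixed neighbourhood of it. A {\bf window} is a compact interval.

\subsection{Factorising the dynamics}

\begin{pro}\label{short}
For each $E$ there is $p_0=p_0(E,m_0)>0$ such that the following hold on families of energy $\le E$.
\begin{itemize}
\item[(i)] Each $\mu(F)$ commutes with $g(P,K)$ for $g\in C_c^\infty(\R^2)$. On families which avoid fixed neighbourhoods of the cuts, $Wg(P,K)\approx g(\wt P,\wt K)W$.
\item[(ii)] Let $0\le F\le1$, and let $f$ be a function of finitely many $\mu(F_j)$ which vanishes where $\mu(F)>p_0$. Then $f\xi$ avoids $\{F\ge1/5\}$.
\end{itemize}
\end{pro}

Thus a region which holds little momentum is empty.

\begin{pro}\label{long}
There is $u=u(E,m_0)$ such that the following hold for $\xi$ of energy $\le E$, for $\tau>0$ and for $|s|\le\tau R$.
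\begin{itemize}
\item[(i)] If $\xi$ lies in a closed interval, then $U(s)\xi$ lies in its closed $u\tau$-neighbourhood.
\item[(ii)] Let $\xi$ avoid the $c$-neighbourhoods of the cuts, where $c>u\tau$. Then $WU(s)\xi\approx\wt U(s)W\xi$, and $U(s)\xi$ avoids their $c'$-neighbourhoods for $c'<c-u\tau$.
\item[(iii)] If $F(x)=x$ near a window in which $\xi$ and $U(s)\xi$ lie, then $U(s)^*\mu(F)U(s)\xi\approx(\mu(F)+sK/R)\xi$.
\end{itemize}
\end{pro}

\subsection{A convex observable}

The {\bf tent} of half-width $\ell$ at $z$ is $(1-|x-z|/\ell)_+$. Take a finite grid of mesh $\ell$. Let $w_z$ be $\mu$ of the tent at the grid point $z$, where the two outermost tents are continued by $1$ to infinity. For $v\in\R$ and $\eta>0$ define, by Lemma~\ref{calc},
\[
\beta_{v,\eta}=\max_{y\in\R}\Big(\sum_z|z-y|\,w_z-\frac{(y-v)^2}\eta\Big).
\]
Grids are always taken to extend well beyond the windows considered. At energy $\le E$ we have
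\begin{equation}\label{beta}
0\lesssim\beta_{v,\eta}-\sum_z|z-v|\,w_z\lesssim\eta(E+1)^2/4 .
\end{equation}
This has two consequences. First, let $f$ have compact support. By Proposition~\ref{short}(ii), $f(\beta_{v,\eta})\xi$ lies in a window which does not depend on the length of the grid. Second, in a window,
\begin{equation}\label{tent}
\frac{\beta_{v+h,\eta}+\beta_{v-h,\eta}-2\beta_{v,\eta}}{2h}=\mu(\text{tent of half-width $h$ at $v$})+O\Big(\frac{\eta+\ell}h\Big).
\end{equation}

\begin{pro}\label{convex}
Given $E$ and $\eta_0>0$, there are $\ell,\tau>0$ with the following property. Consider operators
\[
B(\sigma)=U(\sigma R)^*\,\beta_{v(\sigma),\eta(\sigma)}\,U(\sigma R),\qquad|\sigma|\le\tau,
\]
where $v$ and $\eta\ge\eta_0$ are affine functions, and each $\beta$ is formed with any grid of mesh at most $\ell$. On families of energy $\le E$ which lie in a window, all these operators commute with each other and with the $\mu(F)$. In their joint functional calculus each $B$ is convex and Lipschitz in $\sigma$. The Lipschitz constant depends only on $E$ and the slopes of $v$ and $\eta$.
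\end{pro}

\subsection{Asymptotic velocities}

\begin{teo}\label{vel}
\begin{itemize}
\item[(i)] With $R=t$, the limits $\mu^+(F)=\lim_{t\to\infty}U(t)^*\mu(F)U(t)$ exist strongly on vectors of bounded energy. They commute with each other and with $P,K$. Their joint spectral measure is carried by positive measures on $\R$ with finite support.
\item[(ii)] Let $c_1<\dots<c_{r-1}$ divide $\R$ into open intervals $I_i$, and let $\cH^+(I_i)$ be the subspace where $\mu^+$ is supported in $I_i$. On the subspace where $\mu^+$ has no atom at any $c_i$, the operators $\wt U(-t)W_tU(t)$ converge strongly to a unitary onto $\bigotimes_i\cH^+(I_i)$. It intertwines $\mu^+$ with $\wt\mu^+$, and on its range the adjoints converge strongly to its inverse.
\end{itemize}
\end{teo}

It remains to exclude clusters which spread more slowly than linearly without being bound.

\begin{teo}\label{single}
The subspace where $\mu^+$ has exactly one atom is $\cH_1$, and there $\mu^+=P\delta_{K/P}$.
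\end{teo}

\subsection{The charges left after constraining}

Let $G_f\subset O(V)$ be a closed group which contains $-1$ and commutes with $G$ and $m$. Let $\mathcal A$ be the algebra of observables on $\cH_G$, generated by the spacetime translates of the $\cF(I)^{GG_f}$ for bounded $I$. Put $\cG=G_f/(G_f\cap G)$.

\begin{cor}\label{charges}
The representation of $\mathcal A$ on $\cH_G$ is a sum of irreducible sectors, labelled bijectively by $\wh\cG$. Each sector is spanned by scattering states of stable particles. An irreducible representation of $G_f$ survives the constraint if and only if it occurs in a tensor power of $\cH_1$. In particular, $\cG$ acts faithfully on $\cH_1$.
\end{cor}

\begin{proof}
The field $\psi$ is irreducible, so averaging over $GG_f$ shows that $\mathcal A''$ is the commutant of $\cG$. The space $\cH$ contains all tensor powers of the faithful real representation $V$, hence all irreducible representations of $GG_f$. Those which are trivial on $G$ make up $\wh\cG$. Now apply Theorem~\ref{main}(i).
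\end{proof}

\section{Example}

Take $G=SU(N_c)$, $V=\C^{N_c}\otimes\C^{N_f}$ and a scalar $m$. Let $X_a=igT_a$ with $\operatorname{Tr}T_aT_b=\delta_{ab}/2$. Consider a quark--antiquark singlet whose wave function in the momentum fraction is $\varphi$. By \eqref{q}, the form of $M^2$ on it is
\[
m^2\int_0^1\frac{|\varphi(z)|^2}{z(1-z)}\,dz+\frac{g^2(N_c^2-1)}{4\pi N_c}\int_0^1\!\!\int_0^1\frac{|\varphi(z)-\varphi(z')|^2}{(z-z')^2}\,dz\,dz' .
\]
This is 't~Hooft's operator. At finite $N_c$ these states do not form an invariant subspace, and Theorem~\ref{main} concerns the full Hamiltonian.

For $G_f=U(N_f)$ we get $\cG=U(N_f)/\mathbb Z_{N_c}$. So for all $g,m>0$ there are stable particles of nonzero baryon number, and every physical state is a scattering state of hadrons.

\section{Proofs}

\subsection*{Proof of Proposition~\ref{causal}}

Borchers \cite{Bo} considered adding generators of half-sided translations by the Trotter formula. Since ours is a sum of forms, we use resolvents, as in \cite{La}.

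Put $\cM=\cF(-\infty,0)$. Call an operator $T$ {\em causal} if there is a unital positive map $\Phi:\cM\to\cM$ with $T^*AT\le\Phi(A)$ for all $A\ge0$ in $\cM$. Causal operators are closed under products, convex combinations and weak limits. Indeed $T\mapsto T^*AT$ is convex and weakly lower semicontinuous, and the maps $\Phi$ form a pointwise weakly compact set.

Regard a closed positive form as an operator $L$ with the value $\infty$ on the orthogonal complement of its domain. Let $e_L$ project onto the closure of that domain. Call $L$ causal if $e^{-isL}e_L$ is causal for all $s\ge0$.

{\em The mass term.} The function $\varphi(p)=e^{is/p}$ is inner in the lower half-plane, and $\varphi(-p)=\overline{\varphi(p)}$. As a Fourier multiplier it therefore preserves real functions supported in $\R_-$. So $\dG(m^2/p)$ is causal.

{\em One current.} Let $e_X$ project onto the kernel of $Q=\dG(iX)$. We use the following standard facts on a $U(1)$ current \cite{CR,GLW}. We have $e_X\cH=\cH_B\otimes\mathcal N$, where $\cH_B$ is a Bose Fock space with annihilators $\alpha(k)$, and
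\[
J_X(k)=\sqrt{\kappa k}\,\alpha(k)\otimes1,\qquad\kappa=-\tfrac12\operatorname{Tr}X^2 .
\]
The exponentials of the current smeared in $I$ are even elements of $\cF(I)$ which commute with $Q$. They generate $\cW(I)\otimes1$, and $\cW(\R_-)=\cW(\R_+)'$ is a factor.

The $X$-term of \eqref{q}, restricted to $e_X\cH$, is thus the form of $L_X=(\kappa/\pi)\dG(1/k)\otimes1$. To see that the domains agree, expand $J_X(k)\xi$ in eigenvectors of the conformal Hamiltonian. These are finite-particle vectors in both pictures.

Let $\cM_X$ be the part of $\cM$ commuting with $Q$. The algebra $e_X\cM e_X=\cM_Xe_X$ lies between $\cW(\R_-)\otimes1$ and $\cW(\R_-)\,\overline\otimes\,B(\mathcal N)$. By \cite{GK}, any such algebra has the form $\cW(\R_-)\,\overline\otimes\,\mathcal N_0$. So conjugation by $e^{isL_X}$ maps it into itself, by the same multiplier argument. As $\Omega$ is separating, $\cM_X\cong\cM_Xe_X$. This defines $\Phi$, and $L_X$ is causal.

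{\em Sums.} The form $q$ is now a sum of causal forms $L_1,\dots,L_d$. By the Laplace transform, $T_\tau=d^{-1}\sum_j(1+i\tau dL_j)^{-1}$ is causal. We have
\[
A_\tau:=(1-T_\tau)/\tau=\sum_jf_\tau(L_j),\qquad f_\tau(x)=\frac{ix}{1+i\tau dx}.
\]
For $s>0$, the operator $(1+sA_\tau)^{-1}$ is a convex combination of powers of $T_\tau$, so it is causal.

Put $\xi_\tau=(1+sA_\tau)^{-1}\zeta$. Since $|f_\tau|\le\operatorname{Re}f_\tau+\operatorname{Im}f_\tau$, the numbers $\langle\xi_\tau,|f_\tau|(L_j)\xi_\tau\rangle$ are bounded. Also $|f_\tau(x)|\uparrow x$ as $\tau\downarrow0$. Hence a weak limit $\xi$ of $\xi_\tau$ has $q(\xi)<\infty$. Testing against the form domain gives $\xi=(1+isK)^{-1}e\zeta$. So $(1+isK)^{-1}e$ is causal, and so is $T=U(s)e=\lim_n(1+isK/n)^{-n}e$.

For $0\le A\le1$, the positive operators $\Phi(A)-T^*AT$ and $\Phi(1-A)-T^*(1-A)T$ have sum $1-e$. Therefore $T^*AT=e\Phi(A)e\in\cM^Ge$. \qed

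\subsection*{Proof of Lemma~\ref{cut}}

We claim that a family with bounded $P$ is moderate if and only if, for each $\delta>0$, the events
\begin{equation}\label{events}
N>R^\delta,\qquad\min_ip_i<R^{-\delta},\qquad\cE>R^\delta
\end{equation}
have probability $\approx0$. For necessity, cut off $K$ at $R^{\delta'}$ with $\delta'$ much smaller than $\delta$. Then use $N\le P\dG(1/p)$, the bound \eqref{compare} and Chebyshev's inequality.

For sufficiency, let $\chi$ rise smoothly from $0$ to $1$ on $[R^{-\delta}/2,R^{-\delta}]$. Put $\xi'=\Gamma(\chi(p))\one(\cE\le R^\delta,N\le R^\delta)\xi$, so that $\xi'\approx\xi$. The commutator of $S_a(k)$ with $\Gamma(\chi(p))$ is bounded by $CN\min(1,kR^\delta)$. With \eqref{compare} this gives $q(\xi')=O(R^{3\delta})$, and the claim follows.

On families with gaps, we may replace the $\one_{I_i}$ in $\wh W$ by functions $j_i$ with $\sum j_i^2=1$ which vary smoothly on the scale $\rho$. Up to $O(R^{-\infty})$, these change each momentum by at most $R^{-1/8}$. So $\wh W$ and $\wh W^*$ preserve the boundedness of $P$ and the first two conditions in \eqref{events}.

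On a configuration with a gap at $z$, the Casimir operator of the partons left of $z$ commutes with $\cE$ and is at most $\cE/\rho$. Its nonzero eigenvalues are bounded below. So it vanishes where $\cE\le R^\delta$, for $\delta<1/4$ and large $R$. There every piece is a singlet, and $\cE$ is the sum of the electric energies of the pieces. Thus the third condition is preserved in both directions too. \qed

\subsection*{Proof of Lemma~\ref{mu}}

Between the factors $g(P)$ we may replace $\sqrt p$ by a bounded H\"older function $w(p)$ which vanishes for $p\le0$. We have $[p,F(x/R)]=O(1/R)$. Mollifying $w$ on the scale $R^{-1/2}$ gives $[w(p),F(x/R)]=O(R^{-1/4})$. Likewise $[w(p),j_i]=O(R^{-1/16})$. Second quantisation costs a factor $N\le R^{1/100}$. This proves (i) and (ii).

For (iii), choose a test function $j$ with $\one_{F\ge c}\le j$ and $j^2\le2F/c$. Take $\chi$ as in the last proof. In $j(x_i/R)\Gamma(\chi)\xi$, write $\chi=(\chi/w)w$ in the $i$-th variable and commute $\chi/w$ past $j$. This bounds the expectation of $\dG(j^2)$ in $\Gamma(\chi)g(P)\one(N\le R^{1/100})\xi$ by
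\[
CR^{C\delta}\big(\langle\xi,\mu(F)\xi\rangle+R^{-1/5}\big).
\]
Now choose $\delta$ small. \qed

\subsection*{Three consequences of causality}

Here and in the proof of Proposition~\ref{short}(i), positions are not rescaled.

\begin{lem}\label{local}
Let $s\ge0$, and let all families be moderate.
\begin{itemize}
\item[(a)] If $\xi$ lies in $(z+\rho,\infty)$, then $U(s)\xi$ lies in $(z-2\rho,\infty)$.
\item[(b)] If $\Psi$ and $\wt U(s)\Psi$ are separated, then $U(s)W^*\Psi\approx W^*\wt U(s)\Psi$.
\item[(c)] Let $\zeta$ avoid $[z-2\rho,z+3us+4\rho]$ for some $u>0$, and cut it at $z$. Suppose that $K\le uP$ on the right factor, up to $\approx$. Then the probability of a parton right of $z$ is at least as large in $U(-s)\zeta$ as in $\zeta$, up to $\approx$.
\end{itemize}
\end{lem}

\begin{proof}
Take $z=0$. Let $\chi$ be a smooth cutoff to $[R^{-1/8},R^{1/8}]$. Let $\pi_\pm$ be the spectral projection of $t_\pm=\chi(p)\one_{\pm x>\rho}\chi(p)$ for $[\frac12,1]$. We have $1-\pi_\pm\le2(1-t_\pm)$. So by \eqref{events}, $\Gamma(\pi_\pm)\xi\approx\xi$ whenever $\xi$ lies in $\{\pm x>\rho\}$.

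Since $\pi_\pm=t_\pm\cdot t_\pm^{-1}\pi_\pm$, the trace norm of $\one_{\pm x<0}\pi_\pm$ is $O(R^{-\infty})$. Hence an orthogonal transformation of $L^2(\R)$, equally close to $1$ in trace norm, moves the real and imaginary parts of the range of $\pi_\pm$ into $L^2(\R_\pm)$. It is implemented by an even $G$-invariant unitary within $O(R^{-\infty})$ of $1$; see \cite{Ar}.

Let $(\alpha_i^\pm)$ be orthonormal bases of $\Gamma(\pi_\pm)\cH_G$, and put
\[
A_i\xi=\alpha_i^-\wedge\Gamma(1-\pi_-)\xi,\qquad B_j\xi=\Gamma(1-\pi_+)\xi\wedge\alpha_j^+ .
\]
These are the entries of contractions $\Lambda_-(\alpha_i^-\otimes\xi)=A_i\xi$ and $\Lambda_+(\xi\otimes\alpha_j^+)=B_j\xi$. The $A_i$ belong to the algebra of the modes in $\pi_-$, and the $B_j$ commute with the modes orthogonal to $\pi_+$. After changing $\Lambda_\pm$ by $O(R^{-\infty})$ in norm, we may therefore assume $A_i\in\cM^G$ and $B_j\in(\cM')^G$. By Proposition~\ref{causal}, $A_i$ commutes with $UB_jU^*$, where $U=U(s)$. On separated families, $\Lambda_-\approx\Lambda_+\approx W^*$.

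The projections $Y_\pm=1-\Gamma(1-\pi_\pm)$ are localised in the same way. Up to $\approx$, $\|Y_\pm\xi\|^2$ lies between the probabilities of a parton in $\{\pm x>2\rho\}$ and of a parton in $\{\pm x>0\}$. The lower bound holds because $(1-t_\pm)\chi_1(p)\one_{\pm x>2\rho}=O(R^{-\infty})$ for a slightly narrower cutoff $\chi_1$.

(a) We have $\xi\approx\Lambda_+(\Omega\otimes\xi)$. The operator $U^*Y_-U$ commutes with $\Lambda_+$ and annihilates $\Omega$. So $Y_-U\xi\approx0$.

(b) By Lemma~\ref{cut} we can merge the factors one at a time, so one cut suffices. Write $(U\otimes1)\Psi\approx\sum c_{ij}\alpha_i^-\otimes\alpha_j^+$. Then
\[
U\Lambda_+\Psi\approx\sum c_{ij}\,UB_jU^*A_i\Omega=\sum c_{ij}\,A_iUB_j\Omega\approx\Lambda_-(U\otimes U)\Psi .
\]

(c) The operator $UY_+U^*$ commutes with $\Lambda_-$. So $\|Y_+U^*\zeta\|\approx\|Y_+U^*\xi\|$, where $\xi$ is the right factor of $W\zeta$, the left factor being a spectator. Remove the vacuum component of $\xi$. Put $y=3us+4\rho$ and $y'=3\rho$. It suffices to show $\Gamma(\one_{x<y'})U^*\xi\approx0$.

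The Mellin transform diagonalises $d=\frac12(xp+px)$, and the compression of $\one_{p>0}$ to $L^2(x>0)$ is $(1+e^{-2\pi d})^{-1}$. Consequently, for $N\le R^{1/100}$ and up to $O(R^{-\infty})$,
\begin{equation}\label{sign}
\pm(D-yP)\ge-R^{1/10}\quad\text{on the range of }\Gamma(\one_{p>0}\one_{\pm(x-y)>0}),
\end{equation}
in the sense of spectral subspaces. So $D-yP\ge-R^{1/10}$ on $\xi$.

In the variable $\theta=\log P$ we have $D=-i\partial_\theta$, and
\[
U(D-y'P)U^*=e^{-i\varphi}(D-yP)e^{i\varphi},\qquad\varphi(\theta)=(y-y')P+sK .
\]
We may cut $\xi$ off smoothly to $K\le2uP$ and $R^{-1/100}\le P\le C$. There $\varphi'\ge(y-y')P/3\ge R^{1/5}$, and all derivatives of $\varphi$ are at most $6\varphi'$. By non-stationary phase, $e^{i\varphi}$ raises the spectrum of $D-yP$ by at least $R^{1/8}$, up to $O(R^{-\infty})$. Thus $D-y'P\ge R^{1/9}$ on $U^*\xi$. Now use \eqref{sign} at $y'$ with the lower sign.
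\end{proof}

\subsection*{Proof of Proposition~\ref{short}}

(i) We first show that moderate families spread by at most $R^{1/2}$ during times $|s|\le R^{1/8}$. By reflection and Lemma~\ref{local}(a), it suffices to treat $s\ge0$ and $\xi$ lying in $(-\infty,0)$.

We have $N\le R^{1/100}$ on $\zeta=U(s)\xi$. Averaging over $z$, we find $z\in[R^{1/2}/4,R^{1/2}/2]$ such that $\zeta$ avoids $[z-2\rho,z+5\rho]$. The right factor is moderate, so $K/P\le K^2/m_0^2\le R^{1/16}$ on its non-vacuum part. By Lemma~\ref{local}(c), $\zeta$ lies left of $z$, as required.

Now let $\xi$ be moderate and avoid the $3R^{1/2}$-neighbourhoods of the cuts. Then $\wt U(s)W\xi$ stays separated, and Lemma~\ref{local}(b) gives
\begin{equation}\label{fshort}
U(s)\xi\approx W^*\wt U(s)W\xi,\qquad|s|\le R^{1/8}.
\end{equation}
The same relation holds for translations along the light ray. The assertion on $W$ follows by Fourier transformation.

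With one cut at $z=yR$, the operator $\mu(\one_{(y,\infty)})$ acts on the vectors \eqref{fshort} as the momentum of the right factor. So its commutator with $U(s)$ is $\approx0$ on $\xi$.

For an arbitrary moderate $\xi$, restrict to $N\le R^{1/100}$. The probability of a parton within $3R^{1/2}$ of $z$ has integral $O(R^{0.51})$ in $z$. So the preceding argument applies uniformly to all $y$ outside a set of measure $R^{-1/4}$. Since $F=F(-\infty)+\int F'(y)\one_{(y,\infty)}dy$, we get $[\mu(F),U(s)]\xi\approx0$. Fourier transformation completes (i).

(ii) Replace $\xi$ by $f\xi$. Choose test functions $F_1,j$ with $\one_{F\ge1/5}\le F_1\le\one_{F\ge1/6}\le j$ and $j^2\le7F$. Let $\vartheta$ rise smoothly from $0$ to $1$ on $[1,2]$, and put $\zeta=\vartheta(R^\epsilon\mu(F_1))\xi$.

For small $\epsilon$, part (i) shows that $H\le E+1$ on $\zeta$, up to $\approx$. By Lemma~\ref{mu}(ii), $\zeta$ has a parton where $j\ge1$. Restrict to $N\le R^{1/100}$, and write $j=p^{-1/2}\cdot p^{1/2}j$. The Schwarz inequality gives
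\[
\|\zeta\|^2\lesssim\langle\zeta,\dG(j)\zeta\rangle\lesssim\frac{\sqrt{E+1}}{m_0}\,\|\zeta\|\,\langle\zeta,\mu(j^2)\zeta\rangle^{1/2}\lesssim\frac{\sqrt{7p_0(E+1)}}{m_0}\,\|\zeta\|^2 .
\]
For small $p_0$ this forces $\zeta\approx0$. Then $\mu(F_1)\xi\approx0$, and Lemma~\ref{mu}(iii) applies. \qed

\subsection*{Proof of Proposition~\ref{long}}

(i) As before, let $s\ge0$ and let $\xi$ lie left of $0$. Put $u_0=(E+1)^2/m_0^2$. Place $n>2(E+1)/p_0$ disjoint tents of half-width $5u_0\tau$ in $(0,u\tau)$, where $u=10(n+1)u_0$. Their momenta have sum at most $E+1$. So there is a partition of unity $(f_l)$ in these momenta such that the $l$-th is at most $p_0$ on the support of $f_l$.

Let $F\ge0$ be supported in $[u\tau,\infty)$, and put $\zeta=\mu(F)f_lU(s)\xi$. By Proposition~\ref{short}, $\zeta$ avoids the $4u_0\tau$-neighbourhood of the centre $z$ of the $l$-th tent. Cutting there gives a right factor of energy $\le E$, on which $K\le u_0P$. By Lemmas~\ref{mu}(ii) and \ref{local}(c), $U(-s)\zeta$ has a parton right of $z$, up to $\approx$. Hence $\langle\xi,U(-s)\zeta\rangle\approx0$. Sum over $l$ and apply Lemma~\ref{mu}(iii).

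(ii) The family $W\xi$ has energy $\le E$. Apply (i) to each factor, and then Lemmas~\ref{local}(b) and \ref{cut}.

(iii) Up to $O(R^{-\infty})$, the operators $\sqrt pF(x/R)\sqrt p$ and $\sqrt p(x/R)\sqrt p$ agree on partons in the window whose momenta are smoothly cut off to $[R^{-\delta},C]$. Duhamel's formula gives
\begin{equation}\label{dil}
e^{i\theta\mu(F)}\xi\approx e^{i\theta D/R}\xi,\qquad|\theta|\le1,
\end{equation}
and likewise for $U(s)\xi$. At bounded energy, the group law behind \eqref{boost} gives $U(s)^*e^{i\theta D/R}U(s)\approx e^{i\theta sK/R}e^{i\theta D/R}$. Replace $D/R$ by $\mu(F)$ on both sides. Then take $\theta=R^{-\epsilon}$ with $\epsilon$ small, and expand to first order. \qed

\subsection*{Proof of Proposition~\ref{convex}}

Place adjacent tents of half-width $5\ell$ across a window which contains $\xi$ and all maximising $y$, with a margin. A partition of unity in their momenta reduces us to the case where all but $n_0=\lceil2(E+1)/p_0\rceil$ specified tents have momentum at most $p_0$. Cut at the centres of the tents with small momentum. Each interval of length $10(n_0+1)\ell$ in the window then contains a cut. If $u\tau<\ell$, all the vectors $U(\sigma R)\xi$ avoid the $3\ell$-neighbourhoods of the cuts.

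For a cut $c$ put
\[
\lambda_c=\sum_z\operatorname{sgn}(z-c)(z-v)w_z+\frac\eta4\Big(\sum_z\operatorname{sgn}(z-c)w_z\Big)^2 .
\]
This is the maximum defining $\beta_{v,\eta}$, with $|z-y|$ replaced by $\operatorname{sgn}(z-c)(z-y)$. So $\lambda_c\le\beta_{v,\eta}$ as functions of $w\ge0$.

Let $y$ be a maximiser for $\beta_{v,\eta}$. Comparing it with $y\pm h$ gives
\[
\sum_z(h-|z-y|)_+w_z\le h^2/\eta .
\]
Take $h=\eta_0p_0/4$. Then $w_z\le p_0/2$ for $|z-y|\le h/2$. Choose $\ell$ with $10(n_0+2)\ell<h/2$, and let $c$ be the cut nearest to $y$. The difference $\beta_{v,\eta}-\lambda_c$ is bounded by a multiple of the sum of the $w_z$ with $z$ between $y$ and $c$. Therefore
\[
0\le\beta_{v,\eta}-\max_c\lambda_c\le C\sum_zw_z\,\vartheta(w_{z-\ell})\vartheta(w_z)\vartheta(w_{z+\ell}),
\]
where $\vartheta$ falls from $1$ to $0$ on $[p_0/2,p_0]$. By Proposition~\ref{short}(ii), the three factors $\vartheta$ make the support of the tent at $z$ empty. So each term is $\approx0$, and $\beta_{v,\eta}\approx\max_c\lambda_c$ on $U(\sigma R)\xi$.

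Let $P_i,K_i$ and $D_i=\mu(F)$ refer to the $i$-th factor, where $F(x)=x$ on a large window. They commute with each other and with the $\wt\mu(F')$, by Proposition~\ref{short}(i). Tents reproduce affine functions, and those which straddle a cut are empty. So Proposition~\ref{long} gives $B(\sigma)\xi\approx W^*\Phi_\sigma W\xi$, where
\[
\Phi_\sigma=\max_c\Big[\sum_i\varepsilon_{ic}\big(D_i+\sigma K_i-v(\sigma)P_i\big)+\frac{\eta(\sigma)}4\Big(\sum_i\varepsilon_{ic}P_i\Big)^2\Big].
\]
Here $\varepsilon_{ic}=\pm1$ according as the $i$-th factor is right or left of $c$.

Since $\Phi_\sigma$ commutes with the $\wt\mu(F')$, the operator $B(\sigma)$ commutes with the $\mu(F')$. It thus preserves the class of vectors considered, and the same formula applies to products. Finally, $\Phi_\sigma$ is a maximum of affine functions of $\sigma$ with commuting coefficients and bounded slopes. \qed

\subsection*{Proof of Theorem~\ref{vel}}

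Fix $E,\eta$ and finitely many $v$, and choose $\ell,\tau$ by Proposition~\ref{convex}. Let $(t_n)$ be a sequence with $t_{n+1}/t_n\in[1+\tau/4,1+\tau]$. Let $\beta_n$ be the tuple of operators $U(t_n)^*\beta_{v,\eta}U(t_n)$, formed with $R=t_n$.

For a smooth function $f$ define
\[
L_n^f=\frac{t_{n+1}f(\beta_{n+1})-t_nf(\beta_n)}{t_{n+1}-t_n},\qquad Y_n^f=L_n^f-L_{n-1}^f .
\]
Write $Y_n^v$ when $f$ is a coordinate. For $|j-n|\le1$, rescaling shows that the components of $t_j\beta_j$ are $t_nB(t_j/t_n-1)$, with parameters $(1+\sigma)v$ and $(1+\sigma)\eta$. So in a window $\beta_{n-1},\beta_n,\beta_{n+1}$ commute, and $Y_n^v\gtrsim0$. Taylor's formula gives
\[
Y_n^f=\sum_v\partial_vf(\beta_n)\,Y_n^v+O\big(|\beta_{n+1}-\beta_n|^2+|\beta_{n-1}-\beta_n|^2\big).
\]
For $f_0(\beta)=\sum_v(1+\beta_v)^2$, the derivatives are at least $2$, and the remainder is bounded below by a positive multiple of the same squares. Hence $|Y_n^f|\lesssim C_fY_n^{f_0}$ in a window.

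Let $f$ have compact support. Let $\chi_n=\vartheta(\mu(F))$, taken at time and scale $t_n$. Here $\vartheta$ is as in the last proof, and $F$ rises from $0$ on $[-a,a]$ to $1$ outside $[-a-\tau/8,a+\tau/8]$. For large $a\ge u+1$, Propositions~\ref{short}(ii) and \ref{long}(i) give $\chi_{n+1}\chi_n\approx\chi_n$ and $\chi_nY_n^f\approx Y_n^f$ at energy $\le E$.

Both $\chi_n$ and $\chi_{n+1}$ commute with $L_n^{f_0}$. With $C\ge\sup_n\|L_n^{f_0}\|$ we therefore have
\[
\chi_nY_n^{f_0}\chi_n\lesssim\chi_{n+1}(L_n^{f_0}+C)\chi_{n+1}-\chi_n(L_{n-1}^{f_0}+C)\chi_n .
\]
Summing gives, for $Z_n=|Y_n^f|^{1/2}$ and {\em every} $\xi\in\one(H\le E)\cH_G$,
\begin{equation}\label{kato}
\sum_n\|Z_n\xi\|^2\le C\|\xi\|^2 .
\end{equation}

(i) Write $Y_n^f\approx Z_nZ_n'$ with $|Z_n'|=Z_n$. By \eqref{kato} and the Schwarz inequality, $\sum_nY_n^f\xi$ converges. Here we may cut off the energy of the test vector, by Proposition~\ref{short}(i), and use \eqref{kato} for $E+1$. So $L_n^f\xi$ converges, and so do its weighted means, which are $f(\beta_n)\xi$ up to $O(1/t_n)$. Every sufficiently sparse sequence of times is contained in a sequence $(t_n)$, so the limit exists as $t\to\infty$.

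The vectors $g(H)\zeta$, with $g\in C_c^\infty$ and $\zeta$ a singlet with smooth compactly supported wave functions, are total. As constant families they lie in $\{0\}$, by the short-time bound in the proof of Proposition~\ref{short}. At time and scale $t$ they then lie in $[-u,u]$, where the $\beta$ are bounded. So the $\beta$ themselves converge on these vectors. Letting $\eta,\ell\to0$ in \eqref{tent} gives convergence for tents, and hence for all test functions.

The commutation relations pass to the limit, and so does Proposition~\ref{short}(ii). Thus, almost everywhere in the joint spectrum, $\mu^+(F)<p_0$ implies $\mu^+\{F>1/5\}=0$ for all rational tents $F$. Every point in the support of $\mu^+$ is therefore an atom of mass at least $p_0$.

(ii) Choose $f$ supported where the left side of \eqref{tent} is at most $p_0/2$ for each $v=c_i$. Take $\eta,\ell,\tau$ small compared with $h$. Let $g\in C_c^\infty$ be an energy cutoff, and put
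\[
W_n=\wt U(-t_n)W_{t_n}U(t_n)g(H),\qquad T_n=W_nf(\beta_n),\qquad S_n=\frac{t_{n+1}T_{n+1}-t_nT_n}{t_{n+1}-t_n}.
\]
For $|j-n|\le1$, the range of $f(\beta_j)$ avoids a neighbourhood of each $c_it_n$ at all three times $t_{n-1},t_n,t_{n+1}$, and this neighbourhood contains $c_it_{n\pm1}$. The same is true for a cutoff with slightly larger support than $f$. On such vectors, by Proposition~\ref{long}(ii) and Lemma~\ref{mu}(i), the three maps $W_j$ agree and intertwine the three tuples $\beta_j$ with $\wt\beta_j$. The function $Y_n^f$ vanishes unless some $f(\beta_j)$ is nonzero. Hence
\[
S_n-S_{n-1}\approx W_nY_n^f\approx\wt Z_nW_nZ_n' .
\]
By \eqref{kato} for both models, $S_n$ and $S_n^*$ converge strongly. As in (i), so do $T_n$ and $T_n^*$, and the limits exist as $t\to\infty$.

Suppose that $\xi$ has bounded energy, and that $\mu^+$ vanishes on it within $h$ of the $c_i$. We can choose $f$ with $f(\beta_n)\xi\to\xi$. So $W_n\xi$ converges. By Lemmas~\ref{cut} and \ref{mu}(i) the limit is isometric, has range in $\bigotimes\cH^+(I_i)$, and intertwines $\mu^+$ with $\wt\mu^+$.

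Conversely, let $\Psi$ have bounded energy, and let the $i$-th measure be supported in a compact subset of $I_i$. Proposition~\ref{short}(ii) shows that $\wt U(t)\Psi$ differs by $o(1)$ from a separated family. The same argument shows that $W_n^*\Psi$ converges isometrically. Such $\xi$ and $\Psi$ are dense in the two subspaces. \qed

\subsection*{Proof of Theorem~\ref{single}}

On an eigenvector of $M$, the operator $U(t)$ acts as a function of $P$. The distribution of $\diam$ is then constant in time, so $\mu^+$ has only one atom. We have $\mu^+(1)=P$, and $\int x\,d\mu^+=K$ by Proposition~\ref{long}(iii). This proves one inclusion and the formula.

Call $M_0$ {\bf critical} if there are unit vectors $\varphi_n\in\cK$ and numbers $d_n\to\infty$, $\lambda_n\to M_0^2$ with two properties:
\begin{itemize}
\item at $P=1$, the probability of $\diam\le d_n$ in $\varphi_n$ tends to $1$;
\item the $M^2$-spectrum of $\varphi_n$ is within $\omega_n=o(1/d_n)$ of $\lambda_n$.
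\end{itemize}
Let $\Sigma\subset[m_0,\infty)$ be the set of critical masses.

\medskip\noindent
STEP 1. {\em Let $\xi_n\perp\Omega$ be unit vectors of uniformly bounded energy. Let $d_n\to\infty$ and $d_n=o(T_n)$. Suppose that, for each real $\sigma$, the probability of $\diam>d_n$ in $U(\sigma T_n)\xi_n$ tends to $0$. Then every limit of the mass distributions of $\xi_n$ is supported in $\Sigma$.}

Take $h\in C_c^\infty$ with $\|h\|_2=1$, and put $\xi_{n,k}=h(T_n(K-k))\xi_n$. By Plancherel's theorem,
\[
T_n\int\|\one(\diam>d_n)\xi_{n,k}\|^2dk=\int|\wh h(\sigma)|^2\,\|\one(\diam>d_n)U(\sigma T_n)\xi_n\|^2d\sigma\longrightarrow0 .
\]
The probability measure $T_n\|\xi_{n,k}(P)\|^2dk\,dP$ has the same limits as the distribution of $(K,P)$, and $P$ stays in a compact subset of $(0,\infty)$. Outside a set of vanishing measure, the normalised fibres $\xi_{n,k}(P)\in\cK$ have both properties above. If there is a spectator, we also decompose along a basis for it.

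\medskip\noindent
STEP 2. {\em A propagation estimate over all scales.} Take $\varphi_n$ as in the definition, and suppose that $\varphi_n\to0$ weakly. The compression of $\one(\diam\le d,N\le n)$ to the fibre is compact, since the relative positions and relative momenta are both bounded. So there are $R_n\to\infty$ such that $4R_n\le\diam\le d_n$ with probability tending to $1$. Below, $\sum_R$ runs over the powers of $2$ in $[R_n,d_n]$.

Put $\xi_R=g_R\otimes\varphi_n$, where $g_R$ is a real normalised smooth bump of width $R^{-2/3}$ at $P=1$. Then $\|D\xi_R\|=O(R^{2/3})$. By \eqref{sign}, the probability that all $x_i>R^{3/4}$ is $\approx0$, and so is the probability that all $x_i<-R^{3/4}$. So $\max|x_i|$ and $\diam$ are comparable whenever either is of order $R$ or larger.

Let $U_n(s)=e^{-is(K+\lambda_nP-2\lambda_n)}$ be the evolution in the frame with velocity $\lambda_n$. Its generator is $(\lambda_n(P-1)^2+M^2-\lambda_n)/P$. Hence
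\begin{equation}\label{quasi}
\|U_n(s)\xi_R-\xi_R\|\le C(R^{-1/3}+R\omega_n),\qquad|s|\le R,
\end{equation}
and $\sum_R$ of the right side tends to $0$.

Fix $v,\eta$ and $c$. Proposition~\ref{convex} applies to $B(\sigma)=U_n(\sigma R)^*\beta_{v,\eta}U_n(\sigma R)$. Take $\tau$ so small that $|B(\sigma)-B(0)|\le1$. For large $\Lambda$, choose an increasing smooth function $\Theta$ which is constant beyond $2\Lambda$ and satisfies
\[
\Theta''\ge2\ \text{on }[0,c+2],\qquad\Theta''\ge0\ \text{on }[0,\Lambda],\qquad\Theta''\ge-C/\Lambda\ \text{everywhere}.
\]
Let $\vartheta$ be a smooth cutoff to $[0,c]$, and $\vartheta_\Lambda$ one to $[\Lambda-1,2\Lambda+1]$, each supported within distance $1$ of its interval. Convexity of $B$ and Taylor's formula give
\[
\vartheta(B(0))^2\big(B(\sigma)-B(0)\big)^2\lesssim\Theta(B(\sigma))+\Theta(B(-\sigma))-2\Theta(B(0))+\frac C\Lambda\,\vartheta_\Lambda(B(0)).
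\]
Both sides vanish outside a window, so we may take expectations in $\xi_R$.

By \eqref{quasi}, the terms with $\Theta$ contribute $o(1)$ to $\sum_R$. By \eqref{beta}, Proposition~\ref{short}(ii) and Lemma~\ref{mu}(ii), the vector $\vartheta_\Lambda(B(0))\xi_R$ is carried by an event
\[
C^{-1}\Lambda R\le\max|x_i|\le C\Lambda R ,
\]
with $C$ independent of $\Lambda$. The expectation of $\vartheta_\Lambda(B(0))$ is at most the probability of this event in $\xi_R$, up to $\approx$. These probabilities have a sum over $R$ bounded independently of $\Lambda$, because the corresponding ranges of $\diam$ have bounded overlap. Let $n\to\infty$ and then $\Lambda\to\infty$. Uniformly in $|\sigma|\le\tau$ we obtain
\begin{equation}\label{static}
\sum_R\big\|\vartheta(B(0))\big(B(\sigma)-B(0)\big)\xi_R\big\|^2\longrightarrow0 .
\end{equation}

\medskip\noindent
STEP 3. {\em In the situation of Step 2, $M_0\in\Sigma+\Sigma$.}

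Cover $[-5,5]$ by a grid of small mesh $h$, and call a tent heavy if its momentum is at least $p_0/4$. There are three cases:
\begin{itemize}
\item an outermost tent is heavy;
\item only inner tents are heavy, and they are all within distance $1/4$ of each other;
\item only inner tents are heavy, and two of them are further apart.
\end{itemize}
Take a partition of unity subordinate to small neighbourhoods of these cases. By Lemma~\ref{mu}(ii) and Proposition~\ref{short}(ii), the first two contribute $\approx0$ to the event $\{\diam\ge R,\ \max|x_i|\le4R\}$. In the third case, for small $h$, some tent between the two is not heavy.

By \eqref{tent}, the third case is dominated by finitely many functions $f_j\in C_c^\infty$ of finitely many $\beta_{v,\eta}$. On the support of each $f_j$, one fixed tent has momentum at most $p_0$, and fixed tents on either side of it have momentum at least $p_0/8$. Since $4R_n\le\diam\le d_n$ with probability tending to $1$,
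\[
\liminf_n\sum_{R,j}\|f_j\xi_R\|^2>0 .
\]
On the other hand, \eqref{quasi} and \eqref{static} with $c$ large give
\[
\sum_{R,j}\Big(\int_0^\tau\|(U_n(\sigma R)-1)f_j\xi_R\|^2d\sigma+\frac1{(\log R)^2}\Big)\longrightarrow0 .
\]
So for each $n$ we can choose $R$ and $j$ such that the last summand is $o(\|f_j\xi_R\|^2)$. Put $\zeta_n=f_j\xi_R/\|f_j\xi_R\|$. The denominator is at least $1/\log R$, so all relations $\approx$ survive the division.

Cut at the centre of the empty tent, and put $\Psi_n=W\zeta_n$. Up to $o(1)$, this is a unit vector of bounded energy which lies in a window, and both its factors are orthogonal to $\Omega$. The distribution of $\wt P$ in it converges to the point mass at $1$.

For small $\tau$, Proposition~\ref{long}(ii) gives $\int_0^\tau\|(\wt U_n(\sigma R)-1)\Psi_n\|^2d\sigma\to0$. So $R$ times the generator of $\wt U_n$ tends to $0$ in probability. Hence there are $T_n$ with $T_n/R\to\infty$ such that
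\[
(\wt U_n(\sigma T_n)-1)\Psi_n\to0\qquad\text{for every }\sigma\in\R .
\]
Both factors thus have diameter $O(R)$ at these times. By Step 1, the limit distributions of their masses $M_1,M_2$ are supported in $\Sigma$.

By \eqref{dil}, the dilations $e^{i\theta D/T_n}$ of either factor also fix $\Psi_n$ asymptotically. Conjugating them by $\wt U_n(T_n)$ and using \eqref{boost}, we find that $K_i-\lambda_nP_i\to0$ in probability for $i=1,2$. Therefore $M_i-M_0P_i\to0$, and $M_1+M_2\to M_0$. This proves the claim.

\medskip\noindent
STEP 4. If $\varphi_n$ has a nonzero weak limit point, then $M_0$ is an eigenvalue. So each critical mass is an eigenvalue or a sum of two critical masses. As masses are at least $m_0$, induction shows that $\Sigma$ consists of finite sums of eigenvalues. In particular $\Sigma$ is countable.

Now let $\xi$ be a unit vector of bounded energy on which $\mu^+$ has one atom. By Proposition~\ref{short}(ii), $\diam/t\to0$ in probability in $U(t)\xi$. So Step 1 applies to $\xi_n=U(n)\xi$, if $T_n/n$ tends to $0$ slowly enough. The mass distribution of $\xi$ is therefore carried by the countable set $\Sigma$, and $\xi\in\cH_1$. \qed

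\subsection*{Proof of Theorem~\ref{main}}

(i) By Theorems~\ref{vel}(ii) and \ref{single}, the limit exists. It maps the part of $\cH_1^{\otimes r}$ with $i$-th velocity in $I_i$ unitarily onto the subspace where $\mu^+$ has exactly one atom in each $I_i$, and none at the $c_i$. It intertwines the spectral measures of the velocities.

By Lemma~\ref{cut}, a cut may be moved within an empty interval. So the maps for different $c_i$ agree where both are defined, and they combine to an isometry on $\cH_{\rm as}$. It is onto, because $\mu^+$ has finitely many atoms and vanishes only on $\C\Omega$.

A translation moves the cuts by a bounded amount, and a dilation rescales $t$ and the $c_i$. Neither changes the limit. Internal symmetries commute with $W_t$. Reflection gives the statements for $\Omega_-$.

(ii) Take an orthonormal sequence of eigenvectors in $\cK$ whose eigenvalues tend to $M_0$. It tends weakly to $0$, and it satisfies the definition of a critical mass with $\omega_n=0$. By Steps 3 and 4 above, $M_0$ is a sum of at least two eigenvalues. By (i), the spectrum of $M$ below twice the least mass is pure point, and so it is discrete. \qed

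\end{document}
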